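# The rate–distance tradeoff of LDPC codes, up to a logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider binary linear codes defined by parity checks of weight at most $w$. For every $w\ge3$ and every rate, we determine the best asymptotic relative distance up to one logarithmic factor, with absolute constants. In particular, the supremum of the rates of asymptotically good codes is exactly $(w-2)/(w+1)$; earlier upper bounds gave $(w-1)/w$. We also show that at every relative distance these codes are exponentially smaller than the optimum of Delsarte's linear program. Finally, we prove a stronger form of the conjecture of Shangguan and Yang, and show that bounded check weight cannot attain the Gilbert–Varshamov bound unless that bound can be beaten.

## 1. Introduction

A *$w$-LDPC code* is a binary linear code whose dual is spanned by vectors of weight at most $w$. Throughout, $w\ge3$. Let $R_w(\delta)$ be the largest asymptotic rate of such codes with relative distance at least $\delta$. Let
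$$\delta_w(R)=\sup\{\delta>0:R_w(\delta)\ge R\},$$
with $\sup\emptyset=0$. We write $\log=\log_2$, $h$ for binary entropy, and $p^{*w}=(1-(1-2p)^w)/2$.

### Previous results

Gallager [G] showed that random LDPC codes approach the Gilbert–Varshamov (GV) rate $1-h(\delta)$ as $w\to\infty$. Burshtein, Krivelevich, Litsyn and Miller [BKLM] proved
$$1-R_w(\delta)\ge \frac{h(\delta/2)}{h((\delta/2)^{*w})}.\tag{1}$$
Ben-Haim and Litsyn [BL] refined this and gave bounds by shortening. Iceland and Samorodnitsky [IS] showed that $R_w$ lies strictly below the first bound of McEliece, Rodemich, Rumsey and Welch (MRRW). Shangguan and Yang [SY] enlarged that gap. Alrabiah and Guruswami [AG] improved on [SY] for $w=3$ and $\delta\ge1/6$.

As $\delta\to0$, none of these bounds has limit below $1-1/w$. If columns of weight one are forbidden, [BL] reaches $1-1/(w-1)$. So these results do not identify the rates at which positive relative distance is possible.

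For unrestricted codes, the MRRW bounds were recently improved in [O, AG]. Salmon [Sa] then computed the exact exponent $R_{\rm Del}(\delta)$ of Delsarte's linear program. For large $w$, it is smaller than the LDPC bounds of [IS, SY].

### New results

**Theorem 1.** There are absolute constants $c,C>0$ with the following property. Let $w\ge3$, $0<R<1$ and $r=1-R$.

1. If $r\le\frac3{w+1}$, then $\delta_w(R)=0$. If $r<\frac3{w+1}$, then $w$-LDPC codes of length $n$ and rate at least $R$ have distance $O_{w,R}(\log n)$.
2. If $\frac3{w+1}<r<\frac3w$, put
$$\Delta=w\Big(r-\frac3{w+1}\Big)^2.$$
3. If $r\ge\frac3w$, put $j=\lfloor wr\rfloor$, $f=j+1-wr$, and
$$\Delta=\max\Big\{\frac1w,\frac r{\log(2/r)}\Big\}\cdot\min\Big\{\Big(\frac rf\Big)^{\frac2{j-2}},\ r^{\frac2{j-1}}\Big\}.$$

In cases 2 and 3,
$$c\,\Delta\ \le\ \delta_w(R)\ \le\ C\,\Delta\log(2/\Delta).$$

For fixed $w$ this gives
$$R_w(\delta)=\frac{w-2}{w+1}-\delta^{1/2+o(1)}\qquad(\delta\to0).$$
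For fixed $\alpha>1$ with $2\alpha/(\alpha-1)\notin\mathbb Z$, it gives
$$\lim_{w\to\infty}w\big(1-R_w(w^{-\alpha})\big)=\Big\lceil\frac{2\alpha}{\alpha-1}\Big\rceil,$$
whereas (1) gives only the lower bound $\alpha/(\alpha-1)$.

The upper bounds in cases 2 and 3 use the hypergraph Moore bound of Schmidhuber and Hastings [SH]. The relevance of such bounds to matrices of fixed column weight is well known [NV, BKNPW], and case 3 is a short deduction. Cases 1 and 2 need a structure theorem for arbitrary sparse parity-check matrices (Proposition 6).

At fixed $\delta$ constants matter, and we use a different method.

**Theorem 2.** For all $w\ge3$ and $0<\delta<1/2$,
$$1-R_w(\delta)\ge\frac{1-R_{\rm Del}(\delta)}{1-R_{\rm Del}(\delta^{*w})},\qquad R_w(\delta)\le R_{\rm Del}(\delta)-\big(1-R_{\rm Del}(\delta)\big)\frac{(1-2\delta)^{w+2}}{20\sqrt w}.$$

This follows from Theorem 7 below, which contains (1) and strengthens the LDPC bounds of [SY] and [AG]. For $w=3$ the resulting upper bounds are as follows (see §4.3).

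| $\delta$ | 0.16 | 0.20 | 0.30 | 0.40 |
|---|---|---|---|---|
| [IS], with shortening | 0.4322 | 0.3736 | 0.2270 | 0.0814 |
| [SY], with shortening | 0.4321 | 0.3735 | 0.2269 | 0.0813 |
| One-check method of [AG], with shortening (our evaluation) | 0.421 | 0.360 | 0.206 | 0.0717 |
| This paper | **0.25** | **0.25** | **0.1776** | **0.0701** |

For a subspace $V\le\mathbb F_2^n$, let $Q_V(\lambda)=\sum_{A\in\mathbb F_2^n/V}\lambda^{{\rm wt}(A)}$, where ${\rm wt}(A)$ is the least weight in the coset $A$. For the repetition code of length $s$ this equals
$$\Phi_s(\lambda)=\frac12\sum_t\binom st\lambda^{\min(t,s-t)}.$$

**Theorem 3.** If $V\le\mathbb F_2^n$ has a basis with weights $s_1,\dots,s_m$, then for $0\le\lambda\le1$,
$$Q_V(\lambda)\le(1+\lambda)^n\prod_{i=1}^m\frac{\Phi_{s_i}(\lambda)}{(1+\lambda)^{s_i}}.$$
In particular, if $V$ has full support and is spanned by vectors of weight at most $w$, then $Q_V(\lambda)\le\Phi_w(\lambda)^{n/w}$, as conjectured in [SY].

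Let $R_{\rm lin}(\delta)$ be the best asymptotic rate of all binary linear codes.

**Theorem 4.** For all $w\ge3$ and $0<\delta<1/2$ there is $\varepsilon>0$ such that
$$R_{\rm lin}(\delta)\ge\min\{R_w(\delta),\,1-h(\delta)\}+\varepsilon.$$

Thus, wherever the GV bound is optimal for linear codes, no fixed check weight attains it.

We do not determine $R_w(\delta)$ exactly, and we do not know whether the logarithm in Theorem 1 is needed.

**Conventions.** A code has length $n$, dimension $k$ and distance $d$. Given a $w$-LDPC code, choose a basis of its dual among the vectors of weight at most $w$. This gives a parity-check matrix $H$ with $m=n-k$ independent rows and at most $wm$ ones. Asymptotics are as $n\to\infty$ with the other parameters fixed. Unsubscripted $O(\cdot)$ and $\Omega(\cdot)$ hide absolute constants.

## 2. Theorem 1: upper bounds

### 2.1 Short dependencies

**Hypergraph Moore bound** [SH, Theorem 1.1]. *There are absolute constants $A,B$ such that the following holds for $i\ge3$ and $1\le\ell\le M$. Every $i$-uniform hypergraph on $M$ vertices with more than $BM(M/\ell)^{i/2-1}$ edges has a nonempty set of at most $A\ell\ln(eM/\ell)$ edges covering each vertex an even number of times.*

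Let $\psi(x)=x\ln(e/x)$ for $0<x\le1$, and $\psi(x)=1$ for $x\ge1$. This function is nondecreasing, and $\psi(tx)\le t\psi(x)$ for $t\ge1$.

**Lemma 5.** Fix $i\ge3$ and $\mu,\phi>0$, and put $x=(\mu/\phi)^{2/(i-2)}$. Suppose a binary matrix has at most $\mu n$ rows, has linearly dependent columns, and has at least $\phi n$ columns of weight at most $i$. For large $n$, some nonempty set of $O(\mu n\,\psi(x))$ columns sums to zero.

*Proof.* We may assume the columns are distinct. Using $i$ new rows, pad each column of weight at most $i$ to weight exactly $i$. Add zero rows until there are $M=\lceil2\mu n\rceil$ rows. Put
$$\ell=\big\lceil M\,(2BM/(\phi n))^{2/(i-2)}\big\rceil=O(Mx).$$
If $\ell\le M$, the Moore bound gives at most $AM\psi(\ell/M)$ padded columns with sum zero. The original columns then also sum to zero. If $\ell>M$, then $x=\Omega(1)$, and a minimal dependent set of original columns has at most $\mu n+1$ elements. ∎

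### 2.2 The maximal rate and the structure near it

Call a sequence of $w$-LDPC codes *admissible* if $n\to\infty$, $d/\log n\to\infty$, and the rates converge to a positive limit. Let $n_i$ be the number of columns of $H$ of weight $i$. Put
$$R_0=\frac{w-2}{w+1},\qquad \sigma=(w+1)m-3n=(w+1)(R_0n-k).$$
Let $\Gamma_2$ be the graph whose vertices are the rows of $H$ and whose edges are the columns of weight two.

**Proposition 6.** Every admissible sequence has limiting rate at most $R_0$. Moreover, $\Gamma_2$ has at most $3\sigma+o(n)$ components, and $n_3\ge k-2\sigma-o(n)$.

Step 1 below is the standard cycle argument for degree-two variables; see [TZ, OTA]. The difficulty is that columns of weight one may be numerous, and deleting them creates new ones. An extremal argument handles this.

*Proof.* Let $R^*$ be the supremum of the limiting rates of all admissible sequences. Fix one such sequence, with limiting rate $R$. For large $n$ we have $d>2$, so the columns are nonzero and distinct.

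*Step 1: columns of weight at most two.* Extend $\Gamma_2$ to a graph $\Gamma$ by adding one vertex and regarding each weight-one column as an edge to it. A cycle of $\Gamma$ is a codeword, so $\Gamma$ has girth at least $d$.

The cycle rank of $\Gamma$ (edges minus vertices plus components) is $o(n)$. Indeed, suppose it is at least $\eta n$ infinitely often. Joining the components by bridges gives a graph with the same girth and average degree at least $2+\eta$. Such a graph has girth $O_\eta(\log n)$ [AHL], a contradiction. Hence
$$n_1+n_2\le m+o(n),\qquad \#\{\text{components of }\Gamma_2\}=m-n_2+o(n).\tag{2}$$

*Step 2: columns of weight one.* We claim that
$$\limsup n_1/n\le1-R/R^*.\tag{3}$$
Pass to a subsequence on which $n_1/n\to\nu$. The weight-one columns lie in distinct rows. Delete these columns and their rows. Each deleted coordinate is determined by its row, so the new code has length $n-n_1$ and dimension $k$.

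Fix $K>w/R$. Add weight-one checks forcing to zero all coordinates whose column in $H$ has weight greater than $K$. This costs at most $wn/K$ dimensions. A word of weight $s$ in the resulting code extends to an original codeword of weight at most $(K+1)s$.

The resulting codes are therefore $w$-LDPC, with distance at least $d/(K+1)$. A subsequence of them is admissible, so $(R-w/K)/(1-\nu)\le R^*$. Letting $K\to\infty$ proves (3).

*Step 3: counting ones.* We have $wm\ge3n-2n_1-n_2+n_{\ge4}$, that is,
$$(m-n_1-n_2)+n_{\ge4}\le\sigma+n_1.\tag{4}$$
By (2), the left side is at least $-o(n)$. With (3), this gives
$$0\le(w+1)(R_0-R)+1-R/R^*.$$
This holds for every admissible sequence. Letting $R\to R^*$ yields $R^*\le R_0$.

Substituting back into (3) gives
$$n_1\le(1-R/R_0)n+o(n)=\frac{\sigma}{w-2}+o(n)\le\sigma+o(n).$$
Now (4) gives $m-n_2\le3\sigma+o(n)$ and $n_{\ge4}\le2\sigma+o(n)$. Both remaining assertions follow from (2). ∎

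Proposition 6 proves case 1 when $r<3/(w+1)$. The boundary case follows from case 2, since $\delta_w$ is nonincreasing.

For the other cases, fix a sequence of codes with relative distance at least $\delta>0$ and limiting rate at least $R$. Then $m\le(r+o(1))n$. Counting ones shows that
$$n_{\le i}\ge\Big(1-\frac{wr}{i+1}-o(1)\Big)n.\tag{5}$$

### 2.3 Case 2

Put $\gamma=w^2\big(r-\frac3{w+1}\big)$. Then $0<\gamma<3$ and $\Delta=\gamma^2/w^3$.

If $\gamma\ge1/20$, use (5) and apply Lemma 5 to $H$ with $i=3$, $\mu=4/w$ and $\phi=1/5$. This gives $\delta=O(w^{-3}\log w)$, as required.

Suppose $\gamma<1/20$. Then $\sigma\le\frac{4\gamma}{3w}n+o(n)$ and $R\ge\frac14-\frac1{180}$. By Proposition 6, $n_3\ge n/6$ for large $n$.

We cut $\Gamma_2$ into pieces of small radius and contract them. A similar device is used for turbo-like codes [BMS]. Put $L=\lceil1/\gamma\rceil$, and take a rooted spanning tree of each component. Some residue class of depths modulo $L$ contains at most $m/L$ vertices. Delete the parent edges of these vertices. For large $n$, the number of resulting pieces is at most
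$$3\sigma+m/L+o(n)\le8\gamma n/w<n/6.$$
Each vertex is joined to the top vertex of its piece by a path of fewer than $L$ edges.

Restrict $H$ to its weight-three columns, and replace the rows in each piece by their sum. The new matrix has more columns than rows, and its columns have weight at most three. By Lemma 5 with $\mu=8\gamma/w$ and $\phi=1/6$, it has a nonempty zero-sum set $I$ of columns with
$$|I|=O\big(n(\gamma/w)^3\log(w/\gamma)\big).$$

In $H$, the columns of $I$ have $3|I|$ ones, with an even number in each piece. For each of these ones, add the weight-two columns along the path from its row to the top of its piece. The total is zero modulo 2. We obtain a codeword of weight at most $(1+3L)|I|$, which is nonzero because its support contains $I$. Therefore
$$\delta=O\big(\gamma^2w^{-3}\log(w/\gamma)\big)=O\big(\Delta\log(2/\Delta)\big).$$

### 2.4 Case 3

Let
$$y=\min\{(r/f)^{2/(j-2)},\ r^{2/(j-1)}\}.$$
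Since $0<f\le1$ and $wr<j+1\le4(j-2)$,
$$r^{8/(wr)}\le y\le1.\tag{6}$$
By (5), Lemma 5 applies to $H$ with $\mu=2r$ and either of
$$(i,\phi)=\Big(j,\frac f{2(j+1)}\Big),\qquad (i,\phi)=\Big(j+1,\frac1{2(j+2)}\Big).$$
The factor $(4(i+1))^{2/(i-2)}$ is at most $256$, so one of these choices has $x\le256y$. Using (6),
$$\delta=O\big(ry\ln(e/y)\big)=O\Big(y\Big(r+\frac{\log(1/r)}w\Big)\Big)=O\big(\Delta\log(2/r)\big).$$
Finally, $\Delta\le r$. ∎

## 3. Theorem 1: constructions

Both constructions use Gallager's first-moment method. Arrange $T$ sockets in a line, and give each row an interval of consecutive sockets. Distribute the sockets uniformly at random among columns with prescribed degrees. A matrix entry is the parity of the number of sockets shared by its row and column.

A fixed set of columns with total degree $2b$ *marks* a uniformly random set of $2b$ sockets. Pair the marked sockets consecutively. The marked set is determined by the $b$ left endpoints and the $b$ gaps within pairs. So the probability that the gap sequence lies in a given family of size at most $u^b$ is at most
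$$u^b\binom Tb\Big/\binom T{2b}\le u^b\Big(\frac{eT}b\Big)^b\Big(\frac{2b}T\Big)^{2b}\le\Big(\frac{11ub}T\Big)^b.\tag{7}$$

### 3.1 Case 2

We use a repeat–accumulate code whose accumulator is cut into paths of a fixed length. With $\gamma$ as in §2.3, put $L=\lceil36/\gamma\rceil\le39/\gamma$.

Take $M$ consecutive groups of $L$ rows, where $3\mid M$. Join consecutive rows in each group by columns of weight two. Give each row $w-2$ sockets, and add $N=ML(w-2)/3$ random columns of degree three. All rows have weight at most $w$. We have $T=3N$ and $n=N+M(L-1)\le4N$. The redundancy is at most
$$\frac{ML}n=\frac{3L}{L(w+1)-3}\le\frac3{w+1}+\frac{36}{w^2L}\le r.$$

Consider a nonzero codeword of weight at most $\delta n$ that uses $a$ random columns and $v$ path columns. The path columns are independent, so $a\ge1$. Summing the rows of a group shows that the group contains an even number of marked sockets. Thus $3a=2b$, and each pair lies within one group.

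A path column is used exactly when a pair straddles it. Hence every gap is at most $wL$, and the gaps sum to at most $w(v+b)\le6w\delta N$. There are at most $(eX/b)^b$ sequences of $b$ positive integers with sum at most $X$. So (7) applies with
$$u=\min\{wL,\ 11w\delta N/a\}.$$
Since $u^3a/N\le11w^3L^2\delta$, the expected number of such codewords with a given $a$ is at most
$$\Big(\frac{eN}a\Big)^a\Big(\frac{11ua}{2N}\Big)^{3a/2}\le(C_0w^3L^2\delta)^{a/2},$$
for an absolute constant $C_0$. Take $\delta=1/(9C_0w^3L^2)=\Omega(\Delta)$. The sum over $a\ge1$ is at most $1/2$, so some choice has distance greater than $\delta n$. Let $M\to\infty$.

### 3.2 Case 3

Take $\lfloor fn\rfloor$ columns of degree $j$ and the remaining columns of degree $j+1$. Then $jn\le T=wrn+O(1)$. Use $\lceil T/w\rceil$ rows with at most $w$ sockets each. The rate is at least $R-o(1)$.

A codeword of weight $a$ marks an even number of sockets in each row. So all gaps are at most $w$, and $b\le ja$. Put $z=11wa/n$. By (7), the expected number of codewords of weight $a$ is at most
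$$\sum_{a_1+a_2=a}\frac{(fn)^{a_1}n^{a_2}}{a_1!\,a_2!}\,z^{(ja_1+(j+1)a_2)/2}\le\Big[30w\big(fz^{(j-2)/2}+z^{(j-1)/2}\big)\Big]^a.$$
This is at most $3^{-a}$ whenever
$$z\le z_0:=\min\{(180fw)^{-2/(j-2)},\ (180w)^{-2/(j-1)}\}.$$
Since $w\le(j+1)/r$, we have $z_0\ge720^{-2}y$. Therefore
$$\delta_w(R)=\Omega(y/w).\tag{8}$$

This proves the lower bound when $w\le\log(2/r)/r$. Otherwise, let
$$w'=\big\lceil\max\{3,\log(2/r)\}/r\big\rceil\le w.$$
By (6), the value of $y$ for $w'$ is at least $2^{-8}$. So (8) gives $\delta_w(R)\ge\delta_{w'}(R)=\Omega(r/\log(2/r))=\Omega(\Delta)$. This completes the proof of Theorem 1. ∎

## 4. Below the Delsarte bound

A *channel* $W$ is a pair of finite-dimensional density matrices $\rho_0,\rho_1$ that are exchanged by conjugation with a unitary $U$. Write $\rho_x=G+(-1)^xA$. With $S$ denoting entropy in bits, define
$$\chi(W)=S(G)-S(\rho_0),\qquad \tau(W)={\rm tr}(AG^{-1/2}AG^{-1/2}).$$
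Inverses are taken on the support of $G$. The pretty good measurement (PGM), with elements $\frac12G^{-1/2}\rho_xG^{-1/2}$, errs on a uniform input bit with probability $(1-\tau)/2$.

The channel method for bounding codes is due to [AG]. Salmon [Sa, Theorem 1.1 and Remark 1.2] proved that
$$R_{\rm Del}(\delta)=\inf\{\chi(W):\tau(W)>1-2\delta\}.\tag{9}$$

We use standard facts about quantum entropy [To, Wi]. Processing the output cannot increase $\chi$. Nor can it increase $\tau$, for any pair of states, because $\log(1+\tau)$ is the sandwiched Rényi divergence of order two of $\rho_0$ from $G$.

Let $W_s$ be the channel with outputs $G^{\otimes s}\pm A^{\otimes s}$. It sends through $W$ a uniformly random string of length $s$ whose parity is the input bit. Clearly $\tau(W_s)=\tau(W)^s$.

One obtains $W_{s+1}$ by processing $W_s$: draw a uniform bit $z$, conjugate the first factor by $U^z$, and append $\rho_z$. So $\chi(W_s)$ is nonincreasing in $s$.

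Let $\tau_w(W)$ be the value of $\tau$ for the channel $x\mapsto\rho_x\otimes W_{w-1}(x)$. By data processing, $\tau_w(W)\ge\tau(W)$.

### 4.1 A channel inequality for LDPC codes

**Theorem 7.** If $\tau_w(W)>1-2\delta$, then
$$R_w(\delta)\le\chi(W)-\big(1-R_w(\delta)\big)\chi(W_w).$$

Step 1 of the proof follows [AG]. Step 3 is a quantum version of Gallager's syndrome-entropy argument [G, BKLM]. To join them, we need a strong converse in terms of the code's own output entropy; see [PV] for the classical analogue.

*Proof.* The formula
$$\tau=\sup_{Z=Z^*}\big\{2\,{\rm tr}(AZ)-{\rm tr}(ZG^{1/2}ZG^{1/2})\big\}$$
shows that $\tau$ is lower semicontinuous. Entropy is continuous. By mixing in a small multiple of the identity, we may therefore assume $\rho_0,\rho_1\ge\beta I$ for some $\beta>0$.

Let $\mathcal C$ be a $w$-LDPC code with $d\ge\delta n\ge2$. Put $\rho_c=\bigotimes_i\rho_{c_i}$ and $\bar\rho=2^{-k}\sum_{c\in\mathcal C}\rho_c$.

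*Step 1: decoding succeeds with constant probability.* Send a uniform codeword $c$ and measure with
$$M_{c'}=2^{-k}\bar\rho^{-1/2}\rho_{c'}\bar\rho^{-1/2}\qquad(c'\in\mathcal C),$$
obtaining $\hat c$. Fix a coordinate $i$ that is not identically zero on $\mathcal C$. Summing $M_{c'}$ over $c'_i=x$ shows that $\hat c_i$ is the PGM estimate of the uniform bit $c_i$ from the whole output.

Coordinate $i$ lies in a check of some weight $s$ with $2\le s\le w$. Discard all outputs outside this check. Conjugate the other $s-1$ outputs by $\bigotimes_l U^{z_l}$, where $z$ is a uniform string of even weight. Conditional on $c_i=x$, the result is $\rho_x\otimes W_{s-1}(x)$, which can be processed into $\rho_x\otimes W_{w-1}(x)$. Thus
$$\Pr(\hat c_i\ne c_i)\le p:=(1-\tau_w(W))/2<\delta.$$
Distinct codewords differ in at least $\delta n$ places, so $\Pr(\hat c=c)\ge1-p/\delta>0$.

*Step 2: $k\le S(\bar\rho)-nS(\rho_0)+o(n)$.* Put $\Lambda=-\log\bar\rho$. For each site $i$,
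$$\beta\,I\otimes{\rm tr}_i\bar\rho\ \le\ \bar\rho\ \le\ I\otimes{\rm tr}_i\bar\rho.$$
The logarithm is operator monotone. Hence $\Lambda$ is within $\log(1/\beta)$, in operator norm, of an operator acting trivially at site $i$.

Fix $c\in\mathcal C$, and give operators the inner product ${\rm tr}(\rho_cX^*Y)$. Let $E_i$ be the orthogonal projection onto the operators acting trivially at $i$. Since $\rho_c$ is a product state, the $E_i$ commute and their product projects onto the scalars. From $1-\prod E_i\le\sum(1-E_i)$ we get
$${\rm Var}_{\rho_c}(\Lambda)\le\sum_i\|\Lambda-E_i\Lambda\|^2\le n\log^2(1/\beta).$$
By linearity of $\mathcal C$, conjugation by $\bigotimes_i U^{c_i}$ fixes $\bar\rho$. So the mean ${\rm tr}(\rho_c\Lambda)$ is independent of $c$, and it equals $S(\bar\rho)$.

Let $t=n^{2/3}$, and let $P$ be the spectral projection onto $\{\Lambda\le S(\bar\rho)+t\}$. Then ${\rm tr}P\le2^{S(\bar\rho)+t}$. Chebyshev's inequality gives ${\rm tr}(\rho_cP)=1-o(1)$.

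Let $\rho'_c$ be the part of $\rho_c$ with eigenvalues at most $2^{-nS(\rho_0)+t}$. Chebyshev's inequality also gives ${\rm tr}\rho'_c=1-o(1)$. By the gentle measurement lemma, $\|\rho_c-P\rho'_cP\|_1=o(1)$ uniformly in $c$. Therefore
$$1-\frac p\delta\le2^{-k}\sum_c{\rm tr}(M_cP\rho'_cP)+o(1)\le2^{-k+S(\bar\rho)-nS(\rho_0)+2t}+o(1),$$
which proves Step 2.

*Step 3: each independent check costs entropy.* Send a uniform $X\in\mathbb F_2^n$, with output $B$. The syndrome $Z=HX$ is uniform on $\mathbb F_2^m$. Given any value of $Z$, the output is unitarily equivalent to $\bar\rho$. Let $w_l\le w$ be the weight of row $l$. By subadditivity of conditional entropy,
$$nS(G)-S(\bar\rho)=I(Z;B)\ge\sum_{l=1}^mI(Z_l;B)=\sum_{l=1}^m\chi(W_{w_l})\ge m\,\chi(W_w).$$
With Step 2, this gives $k\le n\chi(W)-(n-k)\chi(W_w)+o(n)$. ∎

### 4.2 Proof of Theorem 2

The channels approaching the infimum in (9) may have unbounded dimension, so we need an estimate that does not depend on it.

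**Lemma 8.** Every channel satisfies $\chi(W_w)\ge\tau(W)^{w+2}/(20\sqrt w)$.

*Proof.* Assume $\tau=\tau(W)>0$, and restrict to the support of $G$. Put
$$q_G(A)=\int_0^\infty{\rm tr}\big[A(G+u)^{-1}A(G+u)^{-1}\big]\,du.$$
This is convex in $G$ by a theorem of Lieb [L]. The second derivative of $t\mapsto(\ln2)S(G+tA)$ is $-q_{G+tA}(A)$. Taylor's formula gives
$$(\ln2)\chi(W)=\frac12\int_0^1(1-t)\big[q_{G+tA}(A)+q_{G-tA}(A)\big]dt\ge\frac12q_G(A).\tag{10}$$

Diagonalize $G$, with eigenvalues $g_a$. Choose a pair $(a,b)$ with probability $|A_{ab}|^2/(\tau\sqrt{g_ag_b})$, and put $Y=\frac12\ln(g_a/g_b)$. Then $Y$ is symmetric, and
$$q_G(A)=\sum_{a,b}|A_{ab}|^2\,\frac{\ln g_a-\ln g_b}{g_a-g_b}=\tau\,\mathbb E\frac Y{\sinh Y},$$
with the quotients extended by continuity. Since $-G\le A\le G$, we have $\tau\,\mathbb E\cosh Y={\rm tr}(AG^{-1}A)\le1$. In particular $\mathbb EY^2\le2/\tau$.

Let $s\in\{w,w+1\}$ be even. For $W_s$, the corresponding variable is a sum of $s$ independent copies of $Y$. It has the law of $F-F'$, where $F,F'$ are independent and identically distributed, with mean zero and variance at most $s/\tau$.

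With probability at least $3/4$ we have $|F|\le2\sqrt{s/\tau}$. This range is covered by at most $5\sqrt{s/\tau}$ disjoint unit intervals. By Cauchy–Schwarz,
$$\Pr(|F-F'|\le1)\ge\frac9{80}\sqrt{\tau/s}.$$
Applying (10) to $W_s$ gives
$$\chi(W_w)\ge\chi(W_s)\ge\frac{\tau^s}{2\ln2\,\sinh1}\cdot\frac9{80}\sqrt{\frac\tau s}\ge\frac{\tau^{w+2}}{20\sqrt w}.\qquad∎$$

To prove Theorem 2, use (9) to choose channels with $\tau(W)>1-2\delta$ and $\chi(W)\to R_{\rm Del}(\delta)$. Since $\tau(W_w)>1-2\delta^{*w}$, (9) also gives $\chi(W_w)\ge R_{\rm Del}(\delta^{*w})$. Substituting this in Theorem 7 proves the first inequality. Substituting Lemma 8 and $R_w\le R_{\rm Del}$ proves the second. ∎

### 4.3 Comparison with earlier bounds

The binary symmetric channel with crossover probability $\delta/2$ has $\tau=(1-\delta)^2>1-2\delta$. For this channel, Theorem 7 is exactly (1).

Next take the pure states $\sqrt{1-\theta}\,|0\rangle\pm\sqrt\theta\,|1\rangle$, with $0<\theta<1/2$. Let $\mu$ be the law of a ${\rm Bernoulli}(\theta)^w$ vector modulo the all-ones vector. In an orthonormal basis indexed by these cosets $s$, an even-weight input $c$ has output $\sum_s(-1)^{c\cdot s}\sqrt{\mu(s)}\,|s\rangle$. It follows that
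$$\chi(W)=h(\theta),\qquad \tau(W)=2\sqrt{\theta(1-\theta)},$$
$$\chi(W_w)=wh(\theta)-S(\mu),\qquad \tau_w(W)=\sum_s\sqrt{\mu(s)\mu(s+e_1)}.$$
The one-check method of [AG] bounds the rate by the capacity $h(\theta)$. Theorem 7 subtracts a positive term from it.

Let $\theta$ decrease to $\frac12-\sqrt{\delta(1-\delta)}$. Since $1-R_w\ge3/(w+1)>1/w$, Theorem 7 and Gibbs' inequality give, for every $0<\lambda\le1$,
$$R_w(\delta)<\frac{S(\mu)}w\le\frac1w\log\Phi_w(\lambda)-\theta\log\lambda.$$
So Theorem 7 strictly improves even the rate bound that the conjecture of [SY] would give by their method.

We also have, for $0<t<1-2\delta$,
$$R_w(\delta)\le(1-t)R_w\Big(\frac\delta{1-t}\Big)+t\,\frac{w-2}{w-1}.\tag{11}$$
In [BL] this slope is obtained when all columns have weight at least two. To remove that assumption, grow a coordinate set $J$ until $|J|\ge tn$, as follows.

- If a check meets both $J$ and its complement, add its $v\le w-1$ new coordinates. The dimension of $\mathcal C|_J$ grows by at most $v-1\le v\frac{w-2}{w-1}$.
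- Otherwise $J$ is a union of components of the Tanner graph. Add one coordinate from a new component. At most $1/\delta$ components support a nonzero codeword, so these steps add at most $1/\delta$ dimensions in total.

Shortening on $J$ proves (11).

For $w=3$, put $a=\theta(1-\theta)$. Then $\mu=(1-3a,a,a,a)$ and $\tau_3=2\sqrt{a(1-3a)}+2a$. At $\theta=0.00866$,
$$\tau_3>0.2,\qquad h(\theta)<0.07178,\qquad \chi(W_3)>0.00186.$$
Theorem 7 gives $R_3(0.4)<0.0701$. Then (11) with $t=1/4$ gives $R_3(0.3)<0.1776$. The other two entries in the last row of the table come from Proposition 6.

## 5. Proof of Theorem 3

The case $\lambda=0$ is trivial. Put $p=\lambda/(1+\lambda)$ and $q=1-p$. Let $b_1,\dots,b_m$ be the basis, and choose $u\in\mathbb F_2^m$ uniformly. Send $\sum_iu_ib_i$ through the binary symmetric channel with crossover probability $p$. The best probability of recovering $u$ is
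$$2^{-m}\sum_{y\in\mathbb F_2^n}\frac{\lambda^{{\rm dist}(y,V)}}{(1+\lambda)^n}=\frac{Q_V(\lambda)}{(1+\lambda)^n}.$$

Each received bit is a noisy observation of a form $\ell(u)=\sum_{i\in I}u_i$. Observations with $I=\emptyset$ can be discarded. We claim that replacing an observation by independent noisy observations of all $u_i$, $i\in I$, cannot lower the best success probability.

Fix the value $z$ of all the other observations. For $x\in\{0,1\}$, let $u^x$ maximize $\Pr(u,z)$ subject to $\ell(u)=x$, and let $a_x$ be the maximum. Before the replacement, $z$ contributes
$$\max(qa_0,pa_1)+\max(pa_0,qa_1)$$
to the best success probability. Since $\ell(u^0)\ne\ell(u^1)$, these two messages differ at some $i\in I$. After the replacement, a decoder can choose between $u^0$ and $u^1$ using the new observation of $u_i$. This achieves the same contribution and proves the claim.

After all replacements, each $u_i$ is observed separately $s_i$ times. The best success probability is then $\prod_i\pi_{s_i}$, where $\pi_s=\Phi_s(\lambda)/(1+\lambda)^s$ is that of the repetition code. This proves the first assertion.

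Extra observations cannot hurt, so $\pi_s\le\pi_w\le1$ for $s\le w$. Full support forces $m\ge n/w$. Hence
$$Q_V(\lambda)\le(1+\lambda)^n\pi_w^{n/w}=\Phi_w(\lambda)^{n/w}.\qquad∎$$

## 6. Proof of Theorem 4

Choose $0<\varepsilon\le1/4$ with
$$\varepsilon+h(\sqrt\varepsilon)\le\frac{1-h(\delta^{*w})}w.$$
Take a $w$-LDPC code with $d\ge\delta n\ge2$. Every coordinate lies in a check, so $m\ge n/w$. Let $E=\{Hx:|x|<\delta n\}$. We claim that
$$\log|E|\le\max\{m,\,nh(\delta)\}-\varepsilon n.\tag{12}$$

Suppose $\log|E|>nh(\delta)-\varepsilon n$. Fix one preimage of weight less than $\delta n$ for each element of $E$, and let $X$ be uniform on these preimages. Let $X'$ have law ${\rm Bernoulli}(\delta)^n$. Their relative entropy, in bits, satisfies
$$D(X\|X')\le nh(\delta)-\log|E|<\varepsilon n.$$
Marton's transportation inequality [M] provides a coupling with
$$\mathbb E|X+X'|\le\sqrt{\tfrac{\ln2}2\,nD(X\|X')}\le n\sqrt\varepsilon.$$
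Each bit of $HX'$ has entropy at most $h(\delta^{*w})$. Therefore
$$\log|E|=S(HX)\le S(HX')+S(X+X')\le m\,h(\delta^{*w})+n\,h(\sqrt\varepsilon)\le m-\varepsilon n.$$
This proves (12).

Now run Varshamov's argument in the syndrome space (compare [Y]). By a union bound, some linear map $F:\mathbb F_2^m\to\mathbb F_2^{\lceil\log|E|\rceil}$ vanishes on no nonzero element of $E$. Since $Hx\ne0$ for $0<|x|<\delta n$, the code $\ker(FH)$ has distance at least $\delta n$. By (12), its rate is at least
$$\min\{k/n,\,1-h(\delta)\}+\varepsilon-1/n.$$
Letting $k/n\to R_w(\delta)$ completes the proof. ∎
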